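\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathcal B}
\newcommand{\Gl}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\DeclareMathOperator{\diver}{div}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em,itemsep=3pt}

\title[Generic finite-time blow-up]{Generic finite-time blow-up in the Keller--Segel system on simply connected domains}
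\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35K55, 35B35, 35B44, 35P15, 37L15}
\keywords{Keller--Segel system, Neumann boundary condition, generic blow-up, Bol's inequality, Neumann sieve}

\begin{document}
\begin{abstract}
Choi and Seo showed that generic solutions of the parabolic--elliptic Keller--Segel system on a disk become unbounded, in finite or infinite time, once the mass reaches $4\pi$. We prove that on every smooth bounded simply connected planar domain, an open dense set of initial data of mass greater than $4\pi$ blows up in finite time. The same holds at each fixed mass above $4\pi$ that is not a multiple of $4\pi$. The threshold is sharp on every such domain. On domains with holes the conclusion holds above $8\pi$, and this value is also optimal: every mass between $4\pi$ and $8\pi$ is carried by an exponentially stable equilibrium on a suitable perforated disk.
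\end{abstract}
\maketitle

\section{Introduction}

On a smooth bounded planar domain with Neumann conditions, the Keller--Segel equation has critical effective mass $\beta=4\pi$, the amount needed to form a singularity at a boundary point. All solutions of smaller mass are bounded. At larger mass, data that are sufficiently concentrated near the boundary blow up in finite time \cite{Nagai2001}. Such a criterion says nothing about a density of arbitrary shape, and blow-up cannot occur for all data, since the constant density is always stationary.

Winkler \cite{Winkler2019} raised the possibility that global solutions are nevertheless exceptional when the mass is large. Choi--Seo \cite{CS} recently proved that \emph{bounded} global solutions are exceptional on a disk: for $\beta\ge4\pi$, the solutions from an open dense set of data either blow up in finite time or grow up in infinite time. On other planar domains they obtained the same alternative for $\beta\ge8\pi$, under a compactness condition. Two questions remain. Does the typical singularity appear in finite time? And what happens between $4\pi$ and $8\pi$ when the domain is not a disk?

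We show that the typical singularity does appear in finite time, and that the answer to the second question depends on topology. The threshold is $4\pi$ on all simply connected domains, whereas the best threshold valid for all planar domains is $8\pi$.

\subsection{Equation and main theorem}

Let $\Sigma$ be a smooth bounded connected planar domain or a smooth closed connected surface with metric $g_0$, and let $A$ be its area. We study the J\"ager--Luckhaus system \cite{JL}
\begin{equation}\label{eq:KS}
 \rho_t=\Delta\rho-\beta\diver(\rho\nabla c),\qquad
 -\Delta c=\rho-A^{-1},\qquad \int_\Sigma\rho=1,\quad\int_\Sigma c=0,
\end{equation}
with $\partial_\nu\rho=\partial_\nu c=0$ on $\partial\Sigma$. As in \cite{CS}, we fix $1<s<3/2$ and give the $H^s$ topology to
\[
 X=\Bigl\{\rho\in H^s(\Sigma):\min\rho>0,\ \int\rho=1\Bigr\},\qquad
 E=\Bigl\{h\in H^s(\Sigma):\int h=0\Bigr\}.
\]
Let $T_{\max}$ be the maximal existence time. We distinguish the global data from the bounded ones:
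\[
 \Gl_\beta=\{\rho_0\in X:T_{\max}=\infty\},\qquad
 \B_\beta=\Bigl\{\rho_0\in\Gl_\beta:\sup_{t\ge0}\|\rho(t)\|_\infty<\infty\Bigr\}.
\]
A pair $(\beta,\rho_0)$ is the same thing as an unnormalized density $\beta\rho_0$ of mass $\beta$. By a \emph{hypersurface} we mean the zero set of a real $C^1$ function, defined on an open subset of $X$, whose derivative vanishes nowhere. A hypersurface is nowhere dense.

\begin{theorem}[Generic finite-time blow-up]\label{thm:main}
Let $\Sigma$ be a smooth bounded simply connected planar domain.
\begin{enumerate}
\item We have $T_{\max}<\infty$ for all $(\beta,\rho_0)$ in an open dense subset of $(4\pi,\infty)\times X$.
\item For each fixed $\beta>4\pi$ with $\beta\notin4\pi\N$, we have $T_{\max}<\infty$ for all $\rho_0$ in an open dense subset of $X$. Moreover, $\Gl_\beta$ is covered by countably many hypersurfaces.
\item For each fixed $\beta\in4\pi\N$, the set $\B_\beta$ is covered by countably many hypersurfaces. Hence $\|\rho(t)\|_\infty\to\infty$ as $t\uparrow T_{\max}\le\infty$ for a residual set of data. This set contains an open dense set if $\partial\Sigma$ has positive curvature.
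\end{enumerate}
\end{theorem}

The number $4\pi$ cannot be lowered on any domain, because $\B_\beta=X$ for $\beta<4\pi$ \cite[Proposition~7.1]{CS} and $\Gl_{4\pi}=X$ \cite{OSS}. On a disk, parts (ii) and (iii) contain the generic singularity statement of \cite[Theorem~1.1]{CS}, and (ii) removes its grow-up alternative for all but a discrete set of masses.

Part (i) has no exceptional mass, but our result on an individual resonant mass level is weaker. We do not prove that finite-time blow-up is generic when $\beta$ is fixed at one of $8\pi,12\pi,\dots$, nor that the curvature condition in the last sentence of (iii) can be dropped.

\subsection{Earlier work on grow-up and on Neumann eigenvalues}

Senba--Suzuki \cite{SSweak,SSglobal} introduced measure-valued limits of Keller--Segel solutions and showed that the atoms formed in infinite time have mass $8\pi$ in the interior and $4\pi$ on the boundary. This does not quantize the total mass, since a diffuse remainder may be present; compare \cite[Corollary~8.1]{CS}. Ohtsuka--Senba--Suzuki \cite{OSS} excluded grow-up for radial solutions with $\beta>8\pi$. For the model with a Dirichlet condition on the chemical, where concentration is interior, the disappearance of the remainder is due to Suzuki, who calls it residual vanishing; see \cite{Suzuki2018}. We need the Neumann counterpart, with atoms on a curved boundary, and prove it in Section~\ref{sec:global}.

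Stability of an equilibrium is a question about the first Neumann eigenvalue of a conformal metric. Extending Szeg\H{o}'s method \cite{Szego}, Bandle \cite{Bandle1972} compared this eigenvalue, on simply connected surfaces with curvature bounded above, with that of a spherical cap no larger than a hemisphere. The area restriction was relaxed by Langford--Laugesen \cite{LL} and removed by Provenzano--Savo \cite{PS}; see also \cite{HLWZ}. Bucur--Laugesen--Martinet--Nahon \cite{BLMN} showed that the comparison can fail in the presence of holes. The same distinction turns out to govern the dynamics of \eqref{eq:KS}.

\subsection{Domains with holes and closed surfaces}

On a closed surface, let $\Lambda_1([g_0])$ be the supremum of the first positive Laplace eigenvalue over unit-area metrics conformal to $g_0$.

\begin{theorem}[Arbitrary topology]\label{thm:other}
\leavevmode
\begin{enumerate}
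\item On every smooth bounded planar domain, the conclusion of Theorem~\ref{thm:main}\textup{(i)} holds on $(8\pi,\infty)\times X$, and that of Theorem~\ref{thm:main}\textup{(ii)} holds for $\beta>8\pi$, $\beta\notin4\pi\N$. On a closed surface, they hold on $(\Lambda_1([g_0]),\infty)\times X$ and for $\beta>\Lambda_1([g_0])$, $\beta\notin8\pi\N$, respectively.
\item The planar constant $8\pi$ is optimal. For every $\beta\in(4\pi,8\pi)$ there is a disk with finitely many smooth holes on which \eqref{eq:KS} has an exponentially asymptotically stable equilibrium. On this domain $\B_\beta$ has nonempty interior.
\end{enumerate}
\end{theorem}

Let $\beta_*(\Sigma)$ be the supremum of the masses of linearly semistable equilibria. In \cite[Section~4.5]{CS} it is shown that $4\pi\le\beta_*\le8\pi$ on planar domains and that $\beta_*=4\pi$ on a disk. Our proofs give $\beta_*=4\pi$ on every simply connected domain, and show that the supremum of $\beta_*$ over planar domains is $8\pi$.

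The covering by hypersurfaces also gives genericity in the sense of measure.

\begin{corollary}[Random initial data]\label{cor:Gauss}
In the fixed-mass cases of Theorems~\ref{thm:main}\textup{(ii)} and~\ref{thm:other}\textup{(i)}, the set $\Gl_\beta$ is null for every Gaussian measure of full support on $A^{-1}+E$.
\end{corollary}

\subsection{Proof strategy}

If $p$ is an equilibrium on a planar domain, the metric $p|dx|^2$ has area one and curvature strictly below $\beta/2$. On a sphere of curvature $\beta/2$, a cap of area one contains a hemisphere exactly when $\beta\ge4\pi$. In Section~\ref{sec:simply} we use Bol's inequality to turn this observation into an explicit unstable direction on any simply connected domain.

Holes can remove this instability. A ring of holes acts as a resistive membrane, across which the chemical potential drops. In Section~\ref{sec:holes} we find explicit stable solutions of the membrane problem for all masses in $(4\pi,8\pi)$, and transfer them to smooth domains.

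Section~\ref{sec:global} shows that global solutions of nonresonant mass are bounded. In a long-time limit, an atom has exactly the critical mass and so cannot absorb anything. A monotonicity formula on shrinking balls then shows that no mass surrounds it, and a strong maximum principle spreads this vacuum over the domain.

Finally, the center-stable manifolds and the dense-range theorem of \cite{CS} make $\B_\beta$ meagre. The set $\Gl_\beta$ is a $G_\delta$, and a meagre $G_\delta$ set is nowhere dense. Thus the identity $\Gl_\beta=\B_\beta$ gives the open-dense conclusion without any compactness theorem for equilibria.

\section{The semiflow and weighted eigenvalues}\label{sec:prelim}

The equilibria of \eqref{eq:KS} are the densities $p=e^u/\int e^u$, where $u$ is a smooth solution of
\begin{equation}\label{eq:MF}
 -\Delta u=\beta\Bigl(\frac{e^u}{\int_\Sigma e^u}-\frac1A\Bigr),\qquad \partial_\nu u=0.
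\end{equation}
Write $\Var_p\phi=\int p\phi^2-(\int p\phi)^2$, and let $\lambda_1(p)$ be the minimum of $\int|\nabla\phi|^2/\Var_p\phi$ over nonconstant $\phi\in H^1(\Sigma)$. Denote the solution map by $S_t$. We use the following results.

\begin{proposition}[Choi--Seo \cite{CS}]\label{prop:CS}
Fix $\beta>0$.
\begin{enumerate}
\item For $T>0$, the set $X_T=\{T_{\max}>T\}$ is open, $S_T:X_T\to X$ is $C^1$, and $DS_T(x):E\to E$ has dense range for all $x\in X_T$.
\item If $\rho_0\in\B_\beta$, then $\rho(t)$ converges in $H^s$ to an equilibrium. Otherwise $\|\rho(t)\|_\infty\to\infty$ as $t\uparrow T_{\max}\le\infty$.
\item If $p$ is an equilibrium with $\lambda_1(p)<\beta$, there are an open neighborhood $V_p$ of $p$ and a $C^1$ graph $M_p$ through $p$, of finite positive codimension, that contains every point whose trajectory is global and stays in $V_p$.
\item Every equilibrium satisfies $\lambda_1(p)<8\pi$ on a planar domain, and $\lambda_1(p)\le\Lambda_1([g_0])$ on a closed surface.
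\item If $\Sigma$ is planar, $\partial\Sigma$ has positive curvature, and $\lambda_1(p)<\beta$ for every equilibrium, then $\B_\beta$ is nowhere dense.
\end{enumerate}
\end{proposition}

In \cite{CS}, part (i) is Section~5.1 and Proposition~5.2; (ii) is Corollary~5.6 and Lemma~5.7; (iii) is in Sections~2.3 and~7; (iv) is in the proofs of Theorems~4.1 and~4.7; and (v) is Proposition~6.2 and Theorem~6.4, combined as in Section~7. By continuous dependence on parameters \cite[Section~3.4]{Henry}, the condition $T_{\max}>T$ is also open in $(\beta,\rho_0)$.

\begin{lemma}\label{lem:stable}
An equilibrium with $\lambda_1(p)>\beta$ is exponentially asymptotically stable in $X$.
\end{lemma}
\begin{proof}
Let $G$ be the inverse of $-\Delta$ on mean-zero functions. By \cite[Section~2.2]{CS}, the linearization at $p$ is self-adjoint with compact resolvent in a weighted $H^{-1}$ space, and its quadratic form is $-Q_p$, where $Q_p(\eta)=\int\eta^2/p-\beta\int\eta G\eta$. For $\int\eta=0$,
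\[
 \Bigl(\int\eta G\eta\Bigr)^2\le\Var_p(G\eta)\int\frac{\eta^2}p
 \le\frac1{\lambda_1(p)}\int\eta G\eta\int\frac{\eta^2}p.
\]
Hence $Q_p(\eta)\ge(1-\beta/\lambda_1(p))\int\eta^2/p$. The spectrum is therefore discrete and negative, and the principle of linearized stability \cite[Theorem~5.1.1]{Henry} applies.
\end{proof}

\section{Simply connected domains and their instability threshold}\label{sec:simply}

Bol's inequality \cite{Bol,BandleBook} states that a smooth compact Riemannian disk with curvature at most $K_0$, area $m$ and boundary length $L$ satisfies $L^2\ge4\pi m-K_0m^2$.

\begin{theorem}[Instability of all equilibria]\label{thm:unstable}
Let $p$ be an equilibrium on a smooth bounded simply connected planar domain $\Sigma$. There is $\phi\in H^1(\Sigma;\C)$ with $\int p\phi=0$ and
\begin{equation}\label{eq:test}
 \int|\nabla\phi|^2-\beta\int p|\phi|^2<\frac{4\pi-\beta}2.
\end{equation}
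Consequently $\lambda_1(p)<\beta$ whenever $\beta\ge4\pi$.
\end{theorem}
\begin{proof}
Let $\Phi:\D\to\Sigma$ be a Riemann map; it extends to a diffeomorphism of the closures. For $a\in\D$ put
\[
 T_a(z)=\frac{z-a}{1-\bar az},\qquad \Phi_a=\Phi\circ T_a^{-1},\qquad p_a=|\Phi_a'|^2\,p\circ\Phi_a .
\]
By conformal invariance, it suffices to find $\phi$ on $\D$ for one of the weights $p_a$. Write $z=e^{t+i\theta}$ with $t\le0$, and set
\[
 m(t)=\int_{|z|<e^t}p_a,\qquad y(t)=\frac{\beta}{4\pi}m(t)-1.
\]

\emph{Step 1: a differential inequality.} By \eqref{eq:MF}, the curvature of $p|dx|^2$ is
\[
 -\frac{\Delta\log p}{2p}=\frac\beta2\Bigl(1-\frac1{Ap}\Bigr),
\]
and its maximum is less than $\beta/2$. Let $L(t)$ be the length of $\{|z|=e^t\}$ in the metric $p_a|dz|^2$. The inequalities of Cauchy--Schwarz and Bol give $2\pi m'\ge L^2>4\pi m-\beta m^2/2$, that is,
\begin{equation}\label{eq:Riccati}
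 y'>1-y^2.
\end{equation}

\emph{Step 2: the test function.} Let $f(t)=\exp\int_t^0y$ and
\begin{equation}\label{eq:phia}
 \phi_a(z)=f(t)e^{i\theta}=z\exp\Bigl(\frac\beta{4\pi}\int_{\log|z|}^0m\Bigr).
\end{equation}
Since $m=O(e^{2t})$, this function is Lipschitz. We have $f'=-yf$, $(yf^2)'=(y'-2y^2)f^2$ and $f(0)=1$. Therefore
\begin{align*}
 \int_\D|\nabla\phi_a|^2-\beta\int_\D p_a|\phi_a|^2
 &=2\pi\int_{-\infty}^0(1+y^2-2y')f^2\,dt\\
 &=2\pi\int_{-\infty}^0(1-y^2-y')f^2\,dt-2\pi y(0).
\end{align*}
By \eqref{eq:Riccati} and $m(0)=1$, inequality \eqref{eq:test} holds for every $a$.

\emph{Step 3: choice of the pole.} The map $V(a)=\int_\D p_a\phi_a$ is continuous on $\D$. The integral in \eqref{eq:phia} lies between $0$ and
\[
 \int_{-\infty}^0m=\int_\D p_0\log\frac1{|T_a|}\le\frac\pi2\|p_0\|_\infty(1-|a|^2).
\]
Thus $\phi_a(z)\to z$ uniformly as $|a|\to1$, and $V(a)=\int_\D p_0T_a+o(1)$. If $a\to\zeta\in\partial\D$, then $T_a\to-\zeta$ pointwise in $\D$, so $V(a)\to-\zeta$. Hence $V$ extends continuously to $\overline\D$ with boundary values $-\zeta$, and it has a zero by Brouwer's theorem. This proves the first assertion. For $\beta\ge4\pi$, the real or the imaginary part of $\phi$ has Rayleigh quotient less than $\beta$.
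\end{proof}

\begin{remark}[Origin of the test function]
The centering argument goes back to Szeg\H{o} \cite{Szego}. Letting the radial profile depend on the weight and on the pole is the method of Provenzano--Savo \cite{PS}, who use a radial eigenfunction. For $4\pi\le\beta<8\pi$, the bound $\lambda_1(p)\le\beta$ can also be deduced from their comparison with spherical caps. The explicit profile \eqref{eq:phia} gives the strict inequality for all $\beta\ge4\pi$ at once.
\end{remark}

\section{Perforated disks and stable equilibria}\label{sec:holes}

Fix $\beta\in(4\pi,8\pi)$. We construct a stable solution first on the plane with a membrane along the unit circle $S^1$, then on a large disk with the membrane, and finally on a smooth domain. Throughout this section $x=re^{i\theta}$ and $t=\log r$.

\subsection{An explicit transmission problem}

Let $b>0$, and let $[\phi]$ denote the outer trace minus the inner trace on $S^1$. On $\V_R=H^1(B_R\setminus S^1)$, $R>1$, consider
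\[
 \E_R(\phi)=\int_{B_R\setminus S^1}|\nabla\phi|^2+\frac1b\int_{S^1}[\phi]^2\,d\theta .
\]
Let $\V_\infty$ be the space of functions that lie in every $\V_R$ and for which $\E_\infty=\sup_R\E_R$ is finite. The natural interface conditions are
\begin{equation}\label{eq:transmission}
 [\partial_r\phi]=0,\qquad[\phi]=b\,\partial_r\phi\quad\text{on }S^1.
\end{equation}

Let $U$ be a radial solution of $-\Delta U=e^U$ in $\R^2\setminus S^1$ that satisfies \eqref{eq:transmission}, and put $y(t)=\frac1{4\pi}\int_{|x|<e^t}e^U-1$. For $t\ne0$ we have $2y'=e^{U+2t}$ and $U_t=-2(1+y)$, hence $y''=-2yy'$. These solutions are parametrized by their value at the origin or, equivalently, by $a=y(0)\in(-1,1)$. The jump of $U$ multiplies $y'$ by $\vartheta=e^{-2b(1+a)}$. Thus
\[
 y'=1-y^2\quad(t<0),\qquad y'=\alpha^2-y^2\quad(t>0),\qquad
 \alpha=\sqrt{a^2+(1-a^2)\vartheta},
\]
and the total mass is $\int e^U=4\pi(1+\alpha)$.

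Now take $a=1/(2+b)$. Then $\alpha\to1$ as $b\to0$ and $\alpha\to0$ as $b\to\infty$, so we may fix $b$ with $4\pi(1+\alpha)=\beta$. From now on $U$ is the corresponding solution. Since $\vartheta^{-1}>e^{2b}>(1+b)^2=1+b/a$ and $2(1-a)<1+b$, we have
\begin{equation}\label{eq:two}
 a(\vartheta^{-1}-1)>b,\qquad(1-a)\vartheta<\tfrac12 .
\end{equation}
These inequalities control the radial and the nonradial modes, respectively.

\begin{lemma}\label{lem:plane}
If $\phi\in\V_\infty$, $0<\int e^U\phi^2<\infty$ and $\int e^U\phi=0$, then $\E_\infty(\phi)>\int e^U\phi^2$.
\end{lemma}
\begin{proof}
After expanding in Fourier series, we must show that
\[
 q_k(f)=\int_{\R\setminus\{0\}}(f'^2+k^2f^2-2y'f^2)\,dt+\frac{(f_+-f_-)^2}b>0,\qquad f_\pm=f(0\pm),
\]
for each real coefficient $f\not\equiv0$ of order $k$, where $\int y'f=0$ if $k=0$.

\emph{Nonradial modes.} Let $k\ge1$, so that $f$ is $H^1$ on both half-lines. Put $g=-y$ for $t<0$ and $g=y'/(1+y)-1$ for $t>0$. This function is bounded and satisfies $g'+g^2=1-2y'$ on each side. Also $g(0-)=-a$, while $\Lambda=-g(0+)=1-(1-a)\vartheta>\frac12$ by \eqref{eq:two}. Integration by parts gives
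\[
 q_k(f)\ge q_1(f)=\int(f'-gf)^2\,dt-af_-^2+\Lambda f_+^2+\frac{(f_+-f_-)^2}b.
\]
By Cauchy--Schwarz, $f_-^2\le(\Lambda^{-1}+b)\bigl(\Lambda f_+^2+(f_+-f_-)^2/b\bigr)$. Since $a(\Lambda^{-1}+b)<1$, the boundary terms are positive definite in $(f_-,f_+)$. So $q_k(f)\le0$ would force $f_\pm=0$ and $f'=gf$, hence $f\equiv0$.

\emph{The radial mode.} Put $M(t)=\int_{-\infty}^t2y'f=-\int_t^\infty2y'f$ and $S=\int2y'f^2$. As $|t|\to\infty$, the function $y'$ is comparable to a decaying exponential, so Cauchy--Schwarz gives $M^2=o(y')$. Also $f=O(|t|^{1/2})$. Hence $S=-\int Mf'-M(0)(f_+-f_-)$, and
\begin{equation}\label{eq:dual}
 S^2\le\Bigl(\int M^2+bM(0)^2\Bigr)\bigl(q_0(f)+S\bigr).
\end{equation}
On each half-line,
\[
 \frac{M'^2}{2y'}-M^2=\frac{(M'+2yM)^2}{2y'}-\Bigl(\frac{yM^2}{y'}\Bigr)'.
\]
Integrating, we obtain
\[
 S-\int M^2-bM(0)^2=\int\frac{(M'+2yM)^2}{2y'}
 +\Bigl(\frac{a(\vartheta^{-1}-1)}{1-a^2}-b\Bigr)M(0)^2 .
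\]
By \eqref{eq:two}, the right-hand side is positive unless $M\equiv0$. Now \eqref{eq:dual} gives $q_0(f)>0$.
\end{proof}

\subsection{Restriction to a large disk}

\begin{lemma}\label{lem:largedisk}
For large $R$, problem \eqref{eq:MF} on $B_R\setminus S^1$, with the Neumann condition on $\partial B_R$ and \eqref{eq:transmission} on $S^1$, has a radial mean-zero solution $u_*$ that is smooth up to the boundary on each side of $S^1$. Its density $p_*=e^{u_*}/\int e^{u_*}$ satisfies
\begin{equation}\label{eq:strict}
 \E_R(\phi)>\beta\Var_{p_*}\phi\qquad\text{for all nonconstant }\phi\in\V_R .
\end{equation}
\end{lemma}
\begin{proof}
The function $h_R=\frac{\beta}{4\pi R^2}(r^2+2b\,\mathbf 1_{\{r>1\}})$ satisfies \eqref{eq:transmission} and $\Delta h_R=\beta/(\pi R^2)$. It is bounded on $B_R$ independently of $R$, and it tends to zero locally uniformly.

Keep $b$ fixed. For $a'$ near $a$, solve the radial equation $-\Delta W=e^{h_R+W}$ with \eqref{eq:transmission}, starting from the central value of the entire solution with parameter $a'$. The solution is decreasing in $r$ and exists on $B_R$. As $R\to\infty$ it converges to that entire solution on bounded sets, uniformly in $a'$. We can therefore fix $r_0>1$ such that $\int_{B_{r_0}}e^{h_R+W}>4\pi(1+\alpha/2)$ for all $a'$ near $a$ and all large $R$. Then $r\partial_rW\le-2-\alpha$ for $r\ge r_0$, and
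\begin{equation}\label{eq:tail}
 e^{h_R+W}\le C(1+r)^{-2-\alpha}\quad\text{on }B_R .
\end{equation}
Hence $\int_{B_R}e^{h_R+W}\to4\pi(1+\alpha(a'))$. At fixed $b$, \eqref{eq:two} gives
\[
 \partial_a(\alpha^2)=2\vartheta\bigl(a(\vartheta^{-1}-1)-b(1-a^2)\bigr)>0 .
\]
The intermediate value theorem yields $a_R\to a$ for which the mass is exactly $\beta$. For this parameter, $u_R=W+h_R$ satisfies $-\Delta u_R=e^{u_R}-\beta/(\pi R^2)$ and $\partial_ru_R(R)=0$. Let $u_*$ be $u_R$ minus its mean, so that $\beta p_*=e^{u_R}$.

Suppose that \eqref{eq:strict} fails along a sequence $R\to\infty$. Then there are $\phi_R$ with
\[
 \int e^{u_R}\phi_R=0,\qquad \E_R(\phi_R)\le\int e^{u_R}\phi_R^2=1 .
\]
They are bounded in each fixed $\V_{R'}$. The trace inequality and Cauchy--Schwarz along rays give $\int\phi_R(re^{i\theta})^2d\theta\le C(1+\log r)$ for $1<r<R$. By \eqref{eq:tail} and Rellich's theorem, a local weak limit $\phi$ satisfies $\int e^U\phi=0$ and $\E_\infty(\phi)\le\int e^U\phi^2=1$. This contradicts Lemma~\ref{lem:plane}.
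\end{proof}

\subsection{Replacing the membrane by holes}

Fix such an $R$. For large $N$ put $\ell=N^{-1/2}$ and $\ell'=\ell+\ell^2$. Divide $S^1$ into $N$ equal arcs, and let $\Theta_N$ be the union of their open middle subarcs of relative length $2\ell/b$. For each component $I$ of $S^1\setminus\Theta_N$, choose a closed set $K_I$ that is convex with smooth boundary in the coordinates $(t,\theta)$, with
\[
 [-\ell,\ell]\times I\subset K_I\subset[-\ell',\ell']\times I .
\]
Then $\Omega_N=B_R\setminus\bigcup_IK_I$ is a smooth connected domain. Its outer normal satisfies
\begin{equation}\label{eq:normal}
 \partial_\nu(t^2)\le0\quad\text{on each }\partial K_I .
\end{equation}
We regard functions on $\Omega_N$ as elements of $L^2(B_R)$ by extending them by zero. The next lemma is an instance of the classical Neumann sieve limit \cite{Damlamian,DelVecchio}. We include its short proof.

\begin{lemma}\label{lem:sieve}
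\leavevmode
\begin{enumerate}
\item If $\|\phi_N\|_{H^1(\Omega_N)}$ is bounded, then a subsequence converges in $L^2(B_R)$ to some $\phi\in\V_R$, and along it $\E_R(\phi)\le\liminf\int_{\Omega_N}|\nabla\phi_N|^2$.
\item There are mean-zero $\phi_N\in H^1(\Omega_N)$ with $\phi_N\to u_*$ in $L^2(B_R)$ and $\int_{\Omega_N}|\nabla\phi_N|^2\to\E_R(u_*)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Identify $\{t<-\ell'\}$ and $\{\ell'<t<\log R\}$ with the two components of $B_R\setminus S^1$ by radial diffeomorphisms that tend to the identity in $C^1$. Along a subsequence, the restrictions of $\phi_N$ converge to some $\phi$, weakly in $\V_R$ and strongly in $L^2$. This accounts for the gradient term of $\E_R$. The functions $g_N(\theta)=\phi_N(\ell',\theta)-\phi_N(-\ell',\theta)$ are bounded in $H^{1/2}(S^1)$ and converge to $[\phi]$ in $L^2$.

Each point of the layer $\Omega_N\cap\{|t|<\ell'\}$ is joined to $\{|t|=\ell'\}$ by a radial segment in $\Omega_N$. The integral of $\phi_N^2$ over the layer is therefore $O(\ell)$. The Dirichlet integral over the layer is at least $(2\ell')^{-1}\int_{\Theta_N}g_N^2$. Let $\bar g_N$ be obtained by averaging $g_N$ over each of the $N$ arcs. The $H^{1/2}$ bound gives $\|g_N-\bar g_N\|_2^2\le C/N=o(\ell)$, and
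\[
 \frac1{2\ell}\int_{\Theta_N}\bar g_N^2=\frac1b\int_{S^1}\bar g_N^2\longrightarrow\frac1b\int_{S^1}[\phi]^2 .
\]
Since $\ell'/\ell\to1$, this proves (i).

(ii) Keep $u_*$ for $|t|\ge\ell$, interpolate linearly in $t$ in the channels $[-\ell,\ell]\times\Theta_N$, and subtract the mean. The channels contribute $2\pi[u_*]^2/b+o(1)$ to the Dirichlet integral.
\end{proof}

\begin{theorem}[Stable equilibria below $8\pi$]\label{thm:holes}
For large $N$, the domain $\Omega_N$ carries an equilibrium $p_N$ with $\lambda_1(p_N)>\beta$.
\end{theorem}
\begin{proof}
\emph{Step 1: a truncated problem.} Let $L=\|u_*\|_\infty+1$. Choose a smooth $F:\R\to(0,\infty)$ that equals the exponential on $[-L,L]$ and is constant near $\pm\infty$. On mean-zero functions define
\[
 J(u)=\tfrac12\E_R(u)-\beta\log\int_{B_R}F(u),\qquad
 J_N(u)=\tfrac12\int_{\Omega_N}|\nabla u|^2-\beta\log\int_{\Omega_N}F(u).
\]
The function $u_*$ is a critical point of $J$. The Hessian there is $\E_R-\beta\Var_{p_*}$, which is coercive by \eqref{eq:strict} and Rellich's theorem. The Taylor remainder of $J(u_*+\phi)$ beyond second order is at most $C\|\phi\|_3^3\le C\|\phi\|_2\|\phi\|_{\V_R}^2$. Hence there is $\sigma>0$ such that $J(u)>J(u_*)$ whenever $0<\|u-u_*\|_2\le\sigma$.

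Let $u_N$ minimize $J_N$ subject to $\|u-u_*\|_{L^2(B_R)}\le\sigma$. By Lemma~\ref{lem:sieve}(ii), this class is nonempty for large $N$ and $\limsup J_N(u_N)\le J(u_*)$. By Lemma~\ref{lem:sieve}(i), it follows that $u_N\to u_*$ in $L^2$. The constraint is thus inactive for large $N$, and
\begin{equation}\label{eq:truncated}
 -\Delta u_N=\frac{\beta F'(u_N)}{\int_{\Omega_N}F(u_N)}-\text{constant},\qquad\partial_\nu u_N=0 .
\end{equation}
The right-hand side has mean zero and is bounded independently of $N$.

\emph{Step 2: removing the truncation.} By elliptic estimates, $u_N\to u_*$ uniformly on $\overline B_R\setminus\{|t|<\eta\}$ for each small $\eta>0$. Since $\Delta(t^2)=2e^{-2t}$, there is $C_1$, independent of $N$ and $\eta$, such that $\pm u_N+C_1t^2$ is subharmonic in $\Omega_N\cap\{|t|<\eta\}$. By \eqref{eq:normal}, its normal derivative on the holes is nonpositive. The maximum principle gives $|u_N|\le\max_{|t|=\eta}|u_N|+C_1\eta^2$ in this region. Taking $\eta$ small and then $N$ large, we obtain $|u_N|\le L$ on $\Omega_N$. Thus \eqref{eq:truncated} is \eqref{eq:MF}, and $p_N=e^{u_N}/\int_{\Omega_N} e^{u_N}$ is an equilibrium.

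\emph{Step 3: stability.} The densities $p_N$ have uniform positive upper and lower bounds on $\Omega_N$, and they converge to $p_*$ almost everywhere. Suppose that $\lambda_1(p_N)\le\beta$ along a subsequence. Take eigenfunctions with $\int p_N\phi_N=0$ and $\int p_N\phi_N^2=1$. Lemma~\ref{lem:sieve}(i) gives a limit with $\Var_{p_*}\phi=1$ and $\E_R(\phi)\le\beta$, contrary to \eqref{eq:strict}.
\end{proof}

\section{Global solutions and total collapse}\label{sec:global}

In this section $\Sigma$ is any smooth bounded planar domain or closed surface, and $t$ again denotes time. Put $n=\beta\rho$ and $v=\beta c$, so that
\[
 n_t=\Delta n-\diver(n\nabla v),\qquad-\Delta v=n-\beta/A .
\]
Let $\kappa(\xi)=8\pi$ at interior points and $\kappa(\xi)=4\pi$ at boundary points.

\begin{proposition}\label{prop:collapse}
If $\rho_0\in\Gl_\beta\setminus\B_\beta$, then every weak limit of $n(t)\,dV$ as $t\to\infty$ is a finite sum $\sum_i\kappa(\xi_i)\delta_{\xi_i}$. Consequently $\Gl_\beta=\B_\beta$ if $\beta\notin4\pi\N$ on a domain, and if $\beta\notin8\pi\N$ on a closed surface.
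\end{proposition}

Fix such a solution. By Proposition~\ref{prop:CS}(ii), $\|n(t)\|_\infty\to\infty$. We study its time translates with the symmetrized weak formulation of \cite{SSweak}.

\subsection{The local weak formulation}

Given $\xi\in\overline\Sigma$, take a conformal chart $\Phi$ with $\Phi(0)=\xi$. At an interior point it is defined on $\overline B_{3R}$. At a boundary point it is defined and smooth on the closed upper half of this disk, and it sends the diameter to $\partial\Sigma$. Write the pulled-back metric as $\omega^{-1}|dx|^2$, normalized by $\omega(0)=1$, and set $m=\omega^{-1}n\circ\Phi$ and $u=v\circ\Phi$. In the boundary case, extend $\omega$, $m$ and $u$ evenly. Then $\omega$ is Lipschitz, and the Neumann conditions give
\[
 \partial_tm=\Delta(\omega m)-\diver(\omega m\nabla u),\qquad-\Delta u=m-\frac\beta{A\omega}
\]
in distributions on $B_{3R}$. Reflection doubles the mass of a boundary atom, so that $\kappa(\xi)$ corresponds to $8\pi$ in both cases.

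Multiply $m$ by a fixed cutoff in $C_c(B_{3R};[0,1])$ that equals one on $B_{2R}$, and keep the name $m$. The function $u+\frac1{2\pi}\log|\cdot|*m$ has Laplacian $\beta/(A\omega)$ in $B_{2R}$. It is bounded in $L^1(B_{2R})$, because $\|v\|_1\le C\beta$. Its gradient is therefore bounded on $B_R$, uniformly in time. For $\psi\in C_c^2(B_R)$ define
\begin{gather*}
 k_\psi(x,y)=-\frac{(\nabla\psi(x)-\nabla\psi(y))\cdot(x-y)}{|x-y|^2},\qquad
 \bar\omega(x,y)=\frac{\omega(x)+\omega(y)}2,\\
 \mathcal R(\psi,m)=\int\omega\Delta\psi\,dm+\frac1{4\pi}\iint\bar\omega\,k_\psi\,dm\,dm .
\end{gather*}
Test the equation with $\psi$. In the logarithmic interaction, write $\omega(x)=\bar\omega(x,y)+O(|x-y|)$ and symmetrize. This gives
\begin{equation}\label{eq:weak}
 \Bigl|\frac d{dt}\int\psi\,dm-\mathcal R(\psi,m)\Bigr|\le C_R\int|\nabla\psi|\,dm,
\end{equation}
where $C_R$ depends on the chart but not on $\psi$ or $t$.

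Since $|k_\psi|\le\|D^2\psi\|_\infty$, finitely many charts and an approximation show that $t\mapsto\int\zeta n(t)$ is uniformly continuous for each $\zeta\in C(\overline\Sigma)$. Given $t_j\to\infty$, we may thus pass to a subsequence such that
\[
 n(t_j+t)\,dV\rightharpoonup\mu_t\qquad\text{locally uniformly in }t\in\R,
\]
where $\mu_t$ is weakly continuous and has mass $\beta$. Let $m_t$ denote the corresponding reflected and truncated measure in a chart.

On the diagonal, define $k_\psi$ as its lower limit. It is then bounded and lower semicontinuous, so $\mathcal R(\psi,\cdot)$ is weakly lower semicontinuous. We integrate \eqref{eq:weak} in time, apply Fatou's lemma, and use the lower semicontinuity of $t\mapsto\mathcal R(\psi,m_t)$. It follows that $\int\psi\,dm_t$ is Lipschitz, and that its lower right Dini derivative satisfies
\begin{equation}\label{eq:Dini}
 D_+\int\psi\,dm_t\ge\mathcal R(\psi,m_t)-C_R\int|\nabla\psi|\,dm_t\qquad\text{for every }t .
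\end{equation}
If $\psi$ is also $C^1$ in time, one adds $\int\partial_t\psi\,dm_t$ on the right.

Given $\eps>0$, we can choose $R$ and then $\tau>0$ so that
\begin{equation}\label{eq:adapted}
 |\omega-1|\le\eps,\qquad m_t(\R^2)\le m_0(\{0\})+\eps\quad(|t|\le\tau).
\end{equation}
The same can be done at any other base time. In the chart computations below, the constants $C$ and those implied by $O(\cdot)$ depend only on $\beta$.

We use compactly supported moments, as in \cite{BCKZ}. Put
\[
 w(x)=(1-|x|^2)_+,\qquad\varphi=w^3,\qquad\varphi_{a,r}(x)=\varphi\Bigl(\frac{x-a}r\Bigr),\qquad k=k_\varphi .
\]
Then $\nabla\varphi=-6w^2x$, $\Delta\varphi=24w-36w^2$, and
\[
 k(x,y)=6w(x)^2+6\bigl(w(x)^2-w(y)^2\bigr)\frac{y\cdot(x-y)}{|x-y|^2}.
\]
We have $|w(x)-w(y)|\le\min\{2,|x|+|y|\}\,|x-y|$. Moreover, $k$ is symmetric and vanishes when $|x|,|y|\ge1$. Hence
\begin{gather}
 |k(x,y)-6w(x)^2|\le C|y|,\qquad|k(x,y)|\le C\bigl(w(x)+w(y)\bigr),\label{eq:k1}\\
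 |k(x,y)-6|\le C\bigl(2-\varphi(x)-\varphi(y)\bigr),\qquad|\Delta\varphi+12|\le C(1-\varphi).\label{eq:k2}
\end{gather}
By continuity, these bounds also hold for the upper and lower limits of $k$ on the diagonal.

\subsection{The atoms of the limit}

The first lemma is the quantization of Senba--Suzuki \cite{SSglobal}, which we need at every time of the limit flow.

\begin{lemma}\label{lem:atoms}
For each $t\in\R$, the measure $\mu_t$ has an atom, and every atom $\xi$ has mass $\kappa(\xi)$.
\end{lemma}
\begin{proof}
We may take $t=0$. Suppose that $\mu_0$ has no atom, and let $\eps>0$. There are $\tau>0$ and a finite cover of $\overline\Sigma$ by small balls, with overlap bounded independently of $\eps$, such that each ball carries mass at most $\eps$ of $n(t_j+t)$ for $|t|\le\tau$ and large $j$. Apply the Gagliardo--Nirenberg inequality $\|f\|_3^3\le C_\Sigma\|f\|_1\|f\|_{H^1}^2$ to the pieces of $n$ in a subordinate partition of unity. For small $\eps$, absorption of the lower-order terms gives $\int n^3\le\int|\nabla n|^2+C_\eps$ at these times. Therefore
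\[
 \frac d{dt}\int n^2\le-2\int|\nabla n|^2+\int n^3\le-A^{-1/2}\Bigl(\int n^2\Bigr)^{3/2}+2C_\eps .
\]
This bounds $\|n\|_2$ on $[t_j,t_j+\tau]$ independently of $j$. Then $\nabla v$ is bounded there in every $L^q$, $q<\infty$, and parabolic smoothing bounds $\|n(t_j+\tau)\|_\infty$. This is a contradiction.

Next take a chart centered at an atom, and suppose that $M=m_0(\{0\})\ne8\pi$. Arrange \eqref{eq:adapted}, take $r<R$ with $C_Rr\le\eps$, and put $I(t)=\int\varphi_{0,r}\,dm_t$. If $|t|\le\tau$ and $I(t)\ge M-\eps$, then $\int(1-\varphi_{0,r})\,dm_t\le2\eps$. By \eqref{eq:k2} and by \eqref{eq:Dini} applied to $\pm\varphi_{0,r}$,
\[
 r^2I'(t)=\frac3{2\pi}M(M-8\pi)+O(\eps)
\]
at almost every such time. Choose $\eps$ so small that the first term dominates. Since $I(0)\ge M$, the function $I$ grows at a rate at least $c_0r^{-2}$ for a time $\tau$: forward in time if $M>8\pi$, and backward if $M<8\pi$. Here $c_0>0$ and $\tau$ do not depend on $r$. For small $r$ this contradicts $I\le M+\eps$.
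\end{proof}

\subsection{Vanishing of the remainder}

By Lemma~\ref{lem:atoms}, the total mass of the atoms of $\mu_t$ takes only finitely many values. After a time translation, assume that it is minimal at $t=0$.

\begin{lemma}\label{lem:vacuum}
For all $t<0$ close to zero, $\mu_t$ vanishes on a nonempty open set.
\end{lemma}
\begin{proof}
\emph{Step 1: the atoms persist.} Take disjoint charts satisfying \eqref{eq:adapted} at the atoms $\xi_i$ of $\mu_0$. All atoms have mass at least $4\pi$, so as $t\to0$ the atoms of $\mu_t$ can accumulate only at the points $\xi_i$. In each chart $m_t(\R^2)\le8\pi+\eps$. Hence $m_t$ has at most one atom in $B_R$, and in a boundary chart this atom lies on the diameter, by symmetry. The atomic mass of $\mu_t$ near $\xi_i$ is thus $0$ or $\kappa(\xi_i)$, and minimality excludes $0$. Fix one of the charts. For small $|t|$ we obtain
\[
 m_t=8\pi\delta_{z(t)}+f_t,\qquad f_t\ge0,\qquad f_t(\R^2)\le\eps,\qquad\lim_{t\to0}z(t)=0 .
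\]

\emph{Step 2: a monotone quantity.} For $t<0$ close to zero, put $r(t)=\sqrt{-t}$ and
\[
 \Psi(t)=\max_{a\in\R^2}\int\varphi_{a,r(t)}\,dm_t\ \ge8\pi .
\]
This function is continuous. A maximizing center satisfies $|a-z(t)|<r(t)$, so the support of its test function shrinks to the origin as $t\uparrow0$. Consequently
\begin{equation}\label{eq:Psilimit}
 \limsup_{t\uparrow0}\Psi(t)\le m_0(\{0\})=8\pi .
\end{equation}

We claim that $D_+\Psi(t)\ge0$ if $\eps$ is small and $t$ is close to zero, in particular so close that $C_Rr(t)\le\eps$. Fix $t$ and a maximizer $a$, and rescale by $x\mapsto(x-a)/r$. The measure becomes $\tilde m=8\pi\delta_e+f$, and we keep the name $\omega$ for the rescaled coefficient. Put $W=\int w\,df\le\eps$. From $8\pi\varphi(e)+\eps\ge8\pi$ we get $w(e)\ge\frac12$. Maximality in $a$ gives $8\pi w(e)^2e=-\int w^2x\,df$, and hence
\begin{equation}\label{eq:center}
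 |e|\le W .
\end{equation}
Keeping $a$ fixed and letting the radius vary, we deduce from \eqref{eq:Dini} that
\begin{equation}\label{eq:Psi}
 r^2D_+\Psi(t)\ge\mathcal R(\varphi,\tilde m)-\eps\int|\nabla\varphi|\,d\tilde m-3\int|x|^2w^2\,d\tilde m .
\end{equation}
By \eqref{eq:center} and $|x|^2w\le\frac14$, the last two terms together are at least $-(\frac34+C\eps)W$.

We expand $\mathcal R(\varphi,\tilde m)$ in powers of $f$. The atom alone contributes
\[
 8\pi\omega(e)\bigl(\Delta\varphi(e)+2k(e,e)\bigr)=O(|e|^2)=O(\eps W)
\]
by \eqref{eq:k2}; the cancellation uses that its mass is exactly $8\pi$. By \eqref{eq:k1}, the part quadratic in $f$ is $O(\eps W)$, and the linear part is
\[
 \int\bigl(\omega\Delta\varphi+4\bar\omega(x,e)k(x,e)\bigr)df
 =\int(24w-12w^2)\,df+O(\eps W+\eps|e|)\ge(12-C\eps)W .
\]
Thus the right-hand side of \eqref{eq:Psi} is at least $(11-C\eps)W\ge0$, as claimed.

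\emph{Step 3: conclusion.} The function $\Psi$ is nondecreasing and at least $8\pi$, so \eqref{eq:Psilimit} gives $\Psi\equiv8\pi$. Using $a=z(t)$ as a competitor, we see that $f_t$ vanishes on $B_{r(t)}(z(t))$.
\end{proof}

\begin{lemma}\label{lem:SMP}
If $\mu_t$ vanishes on a nonempty open set, then $\mu_t$ is purely atomic.
\end{lemma}
\begin{proof}
The minimality assumption is not used here, so we may call the given time $0$. Take a chart satisfying \eqref{eq:adapted} at a point that is not an atom; then $m_t(\R^2)\le\eps$ for $|t|\le\tau$. Suppose that $m_0$ vanishes on a ball $B_r(a_0)\subset B_{R/2}$. Given $a_1\in B_{R/2}$ and $t_1\in(-\tau,0)$, let $a(t)$ be affine with $a(t_1)=a_1$ and $a(0)=a_0$. Put $I(t)=\int\varphi_{a(t),r}\,dm_t$.

For small $\eps$, \eqref{eq:k1} shows that the interaction term is absorbed by the term $24w$ of $\Delta\varphi$. The drift and the motion of the center contribute bounded multiples of $w^2$. Thus, with $w$ evaluated at $(x-a(t))/r$ and with some finite $K$,
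\[
 r^2I'(t)\ge\int(12w-Kw^2)\,dm_t\ge-\frac{K^2}{48}\,I(t)
\]
almost everywhere on $[t_1,0]$. As $I(0)=0$, we get $I(t_1)=0$. Since $a_1$ was arbitrary, $m_{t_1}(B_{R/2})=0$. Letting $t_1\uparrow0$ gives $m_0(B_{R/2})=0$.

Let $Z$ be the finite set of atoms. We have shown that the complement of the support of $\mu_0$ is closed, as well as open, in the connected set $\overline\Sigma\setminus Z$. It is nonempty, so the support is $Z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:collapse}]
By Lemmas~\ref{lem:vacuum} and~\ref{lem:SMP}, the atoms of $\mu_t$ carry the whole mass $\beta$ for $t<0$ close to zero. By Step~1 of Lemma~\ref{lem:vacuum}, the atomic mass at these times equals its minimum over $\R$. Hence every $\mu_t$ is purely atomic, with the weights given by Lemma~\ref{lem:atoms}. The sequence $t_j$ was arbitrary.
\end{proof}

\section{From unstable equilibria to generic finite-time blow-up}

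\begin{lemma}\label{lem:hypersurfaces}
If $\lambda_1(p)<\beta$ for every equilibrium $p$, then $\B_\beta$ is covered by countably many hypersurfaces.
\end{lemma}
\begin{proof}
Take $V_p$ and $M_p$ from Proposition~\ref{prop:CS}(iii). After shrinking $V_p$, one component of the equation of the graph $M_p$ gives a $C^1$ function $g_p:V_p\to\R$ that vanishes on $M_p\cap V_p$ and has nowhere vanishing derivative. Since $X$ is separable, countably many sets $V_{p_i}$ cover the equilibria.

If $x\in\B_\beta$, its trajectory converges to an equilibrium, and so it stays in some $V_{p_i}$ from some integer time $j\ge1$ on. Hence $g_{p_i}(S_jx)=0$. The function $g_{p_i}\circ S_j$ is $C^1$ on the open set $S_j^{-1}(V_{p_i})$. Its derivative vanishes nowhere, because $DS_j$ has dense range. Its zero set is therefore a hypersurface, and these sets cover $\B_\beta$.
\end{proof}

\begin{proposition}\label{prop:generic}
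Let $\beta_0>0$, and suppose that for every $\beta>\beta_0$ all equilibria satisfy $\lambda_1(p)<\beta$. Put $\Gamma=4\pi\N$ on a domain and $\Gamma=8\pi\N$ on a closed surface.
\begin{enumerate}
\item For $\beta\in(\beta_0,\infty)\setminus\Gamma$, the set $\Gl_\beta$ is nowhere dense in $X$ and is covered by countably many hypersurfaces.
\item The set $\Gl=\{(\beta,\rho_0):\beta>\beta_0,\ \rho_0\in\Gl_\beta\}$ is nowhere dense in $(\beta_0,\infty)\times X$.
\end{enumerate}
\end{proposition}
\begin{proof}
In a Baire space, a meagre $G_\delta$ set is nowhere dense: if it were dense in a nonempty open set, it would be both residual and meagre there.

For $\beta\notin\Gamma$, Proposition~\ref{prop:collapse} gives $\Gl_\beta=\B_\beta$. By Lemma~\ref{lem:hypersurfaces}, this set is covered by countably many hypersurfaces, and so it is meagre. It is also a $G_\delta$, since $\Gl_\beta=\bigcap_{j\ge1}X_j$. This proves (i).

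The set $\Gl$ is a $G_\delta$ for the same reason, and its sections are meagre for all but countably many $\beta$. By the Kuratowski--Ulam theorem \cite[Chapter~15]{Oxtoby}, a Borel subset of a product of Polish spaces is meagre if its sections are meagre outside a meagre set of parameters. Thus $\Gl$ is meagre, and (ii) follows.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:unstable}, all equilibria satisfy $\lambda_1(p)<\beta$ when $\beta\ge4\pi$. Parts (i) and (ii) follow from Proposition~\ref{prop:generic} with $\beta_0=4\pi$, on taking the complements of $\overline{\Gl}$ and $\overline{\Gl_\beta}$. Part (iii) follows from Lemma~\ref{lem:hypersurfaces} and Proposition~\ref{prop:CS}(ii),(v).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:other}]
By Proposition~\ref{prop:CS}(iv), Proposition~\ref{prop:generic} applies with $\beta_0=8\pi$ on a planar domain and with $\beta_0=\Lambda_1([g_0])$ on a closed surface. This gives (i). Part (ii) follows from Theorem~\ref{thm:holes} and Lemma~\ref{lem:stable}.
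\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Gauss}]
It suffices to show that a hypersurface $\{g=0\}$ is null. The Cameron--Martin space is dense in $E$. Hence each point of the hypersurface lies in a ball on which $\partial_hg>0$ for some Cameron--Martin vector $h$. Inside this ball, the hypersurface meets each line parallel to $h$ at most once. The conditional measures on these lines are nondegenerate Gaussians, so this piece is null. Countably many such balls cover the hypersurface.
\end{proof}

We finish with the behavior at the threshold. On a disk it is described in \cite[Theorem~8.2]{CS}.

\begin{corollary}[Critical grow-up]
Let $\Sigma$ be a smooth bounded simply connected planar domain and let $\beta=4\pi$. For a residual set of data in $X$, the solution is global, $\|\rho(t)\|_\infty\to\infty$, and every weak limit of $\rho(t)$ as $t\to\infty$ is a Dirac mass on $\partial\Sigma$.
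\end{corollary}
\begin{proof}
All solutions of mass $4\pi$ are global \cite{OSS}. Apply Theorem~\ref{thm:main}(iii) and Proposition~\ref{prop:collapse}.
\end{proof}

\end{document}
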